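\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{tham}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\bi}{\mathbf i}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\OO}{\mathbb O}
\newcommand{\eps}{\epsilon}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}

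\begin{document}

\title[Unitary periods and base change]{Unitary periods of irreducible representations and the geometry of base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a quadratic extension $E/F$ of $p$-adic fields, we determine the dimension of the space of functionals invariant under a unitary group on every smooth irreducible representation of $GL_n(E)$. It is the multiplicity of an intersection complex in the pure part of a direct image under the base change map of Langlands parameters. We deduce that this dimension is preserved by the Zelevinsky involution, and that Jacquet's conjecture on unitary periods holds for $n\le 9$ and for all representations with rigid multisegments.
\end{abstract}

\maketitle

\section{Introduction}
Fix a quadratic extension $E/F$ of $p$-adic fields, with Galois involution $\tau$ and associated character $\eta$ of $F^\times$. The group $G_n=GL_n(E)$ acts on the set $X_n$ of invertible Hermitian matrices by $x\cdot g={}^tg^\tau xg$, and the stabilizer $G_n^x$ is a unitary group. The two orbits are separated by the sign $\kappa(x)=\eta((-1)^{\lfloor n/2\rfloor}\det x)$, and $G_n^x$ is quasi-split unless $n$ is even and $\kappa(x)=-1$. For a smooth representation $\pi$ of $G_n$ put
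$$m_x(\pi)=\dim\Hom_{G_n^x}(\pi,\C).$$
We call $\pi$ \textit{distinguished by} $G^x_n$ if $m_x(\pi)\neq0$.

An irreducible distinguished representation satisfies $\pi\cong\pi^\tau$ \cite[Theorem 6.1]{FLO}, so it is a base change from $GL_n(F)$. Jacquet \cite{Jac} conjectured the converse, which is to be understood for the quasi-split group, and Feigon, Lapid and Offen refined his conjecture \cite[\S6]{FLO}. Behind it lies a more precise problem, the second of the two posed in the introduction of \cite{BP}.

\textit{Compute $m_x(\pi)$ for every irreducible representation $\pi$ of $G_n$.}

In \cite{FLO}, Jacquet's conjecture was proved for generic, ladder and unitarizable representations. The numbers $m_x(\pi)$ were computed there for ladders and for generic representations in general position. Beuzart-Plessis \cite{BP} completed the generic case: the sum of $m_x(\pi)$ over the two orbits is the degree of base change at $\pi$, as predicted in \cite{FLO} and by Prasad \cite{Pra}.

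We solve the problem for all irreducible representations. By Proposition \ref{reduction}, it is enough to consider those whose cuspidal support is $\sum_{i\in\mathbb Z}d_i\,\nu^i\rho$, where $\nu=|\det|_E$ and $\rho\cong\rho^\tau$ is cuspidal. Let $V=\bigoplus V_i$ be a graded complex vector space with $\dim V_i=d_i$. Let $\bG=\prod GL(V_i)$, and let $\bE$ be the space of endomorphisms of $V$ of degree $-1$. The $\bG$-orbits $\OO_\m\subset\bE$ are indexed by multisegments $\m$. They are the Langlands parameters of the irreducible representations $\pi(\m)$ with the given support. An extension of a parameter $y\in\bE$ from $E$ to $F$ amounts to an involution commuting with $y$. Thus base change is the projection
$$f:Y=\{(y,\theta)\in\bE\times\bG\::\:\theta^2=1,\ \theta y=y\theta\}\longrightarrow\bE .$$
The variety $Y$ is smooth, but $f$ is in general not proper. The perverse sheaf $\pH^k(f_!\C_Y)$ has weights $\le k$, and we keep its top weight. With $IC_\m$ the intersection complex of $\overline{\OO}_\m$, put
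$$\Omega(\m)=\bigoplus_k\Hom\left(IC_\m,\ \Gr^W_k\,\pH^k(f_!\C_Y)\right).$$
The map $\theta\mapsto-\theta$ splits this space into eigenspaces $\Omega(\m)^{\pm1}$.

\begin{tham}[Theorem \ref{main}]\label{A}
For every multisegment $\m$ and every $x\in X_n$,
$$m_x(\pi(\m))=\dim\Omega(\m)^{\kappa(x)}.$$
\end{tham}

For the open orbit, $\Omega(\m)$ is the compactly supported cohomology of the generic fibre of $f$, and we find the formula of \cite{BP} again. That formula is an input to our proof. In general the answer is geometric rather than a closed combinatorial expression. Theorem \ref{algebraic} gives an equivalent form in terms of explicit polynomials, which reduces each case to finite linear algebra. It also reveals a symmetry.

\begin{tham}[Theorem \ref{zel}]\label{B}
If $\pi^t$ is the Zelevinsky dual of an irreducible representation $\pi$ of $G_n$, then $m_x(\pi^t)=m_x(\pi)$ for all $x$.
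\end{tham}

For example, an irreducible unramified representation is a product of $t$ characters and is dual to a generic representation. It therefore has $m_x=2^{t-1}$ for all $x$.

A multisegment $\m$ is \textit{rigid} if the conormal bundle of $\OO_\m$ has an open $\bG$-orbit; see \cite{LM} for the role of this condition in representation theory.

\begin{tham}[Theorem \ref{jacquet}]\label{C}
Jacquet's conjecture holds for all $n\le9$. For arbitrary $n$, it holds for the representations whose multisegment on each Galois-stable cuspidal line is rigid, or is supported on five consecutive points.
\end{tham}

We do not assert the conjecture for arbitrary representations. In general, it is Theorem \ref{A} that decides distinction.

Our starting point is the idea of Gurevich \cite[Lemma 3.3]{Gur}, used by him for the subgroup $GL_n(F)$. When the segments of a standard module are suitably ordered, no orbit that cuts a segment can carry an invariant functional. A related analysis for unitary groups appears in \cite[\S6]{FLO}. The functionals on an irreducible representation are those on its standard module that vanish on the maximal subrepresentation. For ladders, that subrepresentation is known explicitly. In general it is not, and we treat all standard modules at once. The ordering argument gives generators, and an upper bound, for a single module over a quiver Hecke algebra which governs all the periods. We identify this module with the equivariant homology of a variety built from $f$. That periods should be expressed by a direct image of this kind is in the spirit of \cite{Pra} and \cite{BZSV}.

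Section 2 collects the geometric lemma and the results we need from \cite{FLO}. Section 3 treats standard modules, and Section 4 computes the module of periods. Theorem \ref{A} is proved in Section 5, and Theorems \ref{B} and \ref{C} in Section 6.

\section{Periods of induced representations}

All representations are smooth and complex, and $\times$ denotes normalized parabolic induction. For a representation $\pi$ of $G_n$, consider the space of coinvariants
$$\cC(\pi)=(\pi\otimes C_c^\infty(X_n))_{G_n}.$$
The functor $\cC$ is right exact. Multiplication by $\kappa$ induces an involution $\omega$ of $\cC(\pi)$, whose $\kappa(x)$-eigenspace is dual to $\Hom_{G^x_n}(\pi,\C)$. We identify $\cC(\nu^s\pi)$ with $\cC(\pi)$ by means of the function $\nu^{s/2}$ on $X_n$.

\subsection{The geometric lemma}
Let $P=MU$ be the standard parabolic subgroup of type $(n_1,\dots,n_t)$, and let $\sigma_i$ be a representation of $G_{n_i}$. With $r_P$ the normalized Jacquet functor, Frobenius reciprocity gives
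\begin{equation}\label{frob}
\cC(\sigma_1\times\cdots\times\sigma_t)=\left(\sigma_1\otimes\cdots\otimes\sigma_t\otimes r_P\,C_c^\infty(X_n)\right)_M .
\end{equation}
The set $X_P^\circ=(X_n\cap M)\cdot U$ is open in $X_n$. We identify $r_P\,C_c^\infty(X^\circ_P)$ with $C_c^\infty(X_n\cap M)$ by sending $\Phi$ to the function
$$x=\mathrm{diag}(x_1,\dots,x_t)\ \longmapsto\ \prod_j\eta(\det x_j)^{n_1+\cdots+n_{j-1}}\ \delta_P(x)^{1/4}\int_U\Phi(x\cdot u)\,du .$$
This yields a \textit{product map}
$$\cC(\sigma_1)\otimes\cdots\otimes\cC(\sigma_t)\to\cC(\sigma_1\times\cdots\times\sigma_t),\qquad c_1\otimes\cdots\otimes c_t\mapsto c_1\cdots c_t .$$
It is natural in the $\sigma_i$, and associative by Fubini's theorem.

The $P$-orbits on $X_n$ filter the Jacquet module in \eqref{frob}. We say that an orbit \textit{contributes} if its subquotient has non-zero coinvariants. By right exactness, an open $P$-stable set containing all contributing orbits accounts for the whole of \eqref{frob}. We recall the following from \cite[Lemma 6.4 and Theorem 6.1]{FLO}.

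\begin{lem}\label{geom}
A $P$-orbit is given by a symmetric matrix $(n_{ij})$ of non-negative integers with row sums $n_i$, and by classes of Hermitian forms of ranks $n_{ii}$. It lies in $X_P^\circ$ exactly when the matrix is diagonal. Its contribution is the space of coinvariants of
$$\textstyle\bigotimes_i r_{(n_{it},\dots,n_{i1})}(\sigma_i)$$
under the subgroup which is unitary in the blocks $(i,i)$, and acts by $g$ and $({}^tg^{\tau})^{-1}$ in the blocks $(i,j)$ and $(j,i)$.

In particular, if the $\sigma_i$ have finite length and the orbit contributes, then this Jacquet module has an irreducible subquotient $\bigotimes\sigma_{ij}$ with $\sigma_{ji}\cong\sigma_{ij}^\tau$ for all $i,j$.
\end{lem}

Suppose that the $\sigma_i$ have finite length. A functional $\alpha$ on $\bigotimes\cC(\sigma_i)$ extends to a meromorphic family of \textit{open periods} $J(\alpha,\lambda)$ on $\cC(\nu^{\lambda_1}\sigma_1\times\cdots\times\nu^{\lambda_t}\sigma_t)$, equal to $\alpha$ on products. Its values have a common denominator (\cite[Theorem 2.8]{BD}, \cite{FLO}).

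If the product map is onto, it is bijective. Indeed, restrict $J(\alpha,\lambda)$ to a generic line through $0$. The leading coefficient of a pole at $0$ would be a non-zero functional vanishing on all products. So there is no pole, and every $\alpha$ extends.

A \textit{cuspidal line} is a set $\{\nu^i\rho\}_{i\in\mathbb Z}$ with $\rho$ irreducible cuspidal. It is $\tau$-stable only if $\rho\cong\rho^\tau$. An irreducible $\pi\cong\pi^\tau$ can be written as
$$\pi=\pi_1\times\cdots\times\pi_k\times\sigma\times\sigma^\tau,$$
where the $\pi_j$ are supported on distinct $\tau$-stable lines, and no line meets the supports of both $\sigma$ and $\sigma^\tau$.

\begin{prop}\label{reduction}
In this notation, $m_x(\pi)=\sum\prod_jm_{x_j}(\pi_j)$. The sum is over the tuples of orbits $(x_1,\dots,x_k)$ for which $x$ is equivalent to the direct sum of the $x_j$ and a split form.
\end{prop}
\begin{proof}
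For $\sigma\times\sigma^\tau$, Lemma \ref{geom} shows that only the closed orbit, with $n_{11}=n_{22}=0$, contributes. It consists of split forms, and its contribution is a one-dimensional quotient of $\cC(\sigma\times\sigma^\tau)$, hence the whole space. For the $k+1$ factors $\pi_1,\dots,\pi_k,\sigma\times\sigma^\tau$, only diagonal matrices contribute. So the product map is bijective, and it is compatible with direct sums of forms.
\end{proof}

\subsection{Normalized open periods}
Let $\delta\cong\delta^\tau$ be essentially square-integrable. It is the base change of two representations $\delta^+\not\cong\delta^-=\delta^+\eta$. The space $\cC(\delta)$ is two-dimensional. The functionals attached to $\delta^\pm$ in \cite{FLO} are dual to a basis $v^\pm$, whose two lines are exchanged by $\omega$.

Put $I_\delta(\lambda)=\nu^{\lambda_1}\delta\times\cdots\times\nu^{\lambda_m}\delta$, and $v_\eps=v^{\eps_1}\cdots v^{\eps_m}$ for $\eps\in\{\pm\}^m$. For $w\in S_m$, let $\mathcal N(w,\lambda):I_\delta(\lambda)\to I_\delta(w\lambda)$ be Shahidi's normalized intertwining operator, which preserves the Jacquet integrals. These operators are multiplicative in $w$. For the simple reflection $s_k$, the operator $\mathcal N(s_k,\lambda)$ is holomorphic along $\lambda_k=\lambda_{k+1}$ and is the identity there.

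The next proposition restates \cite[Theorem 12.4]{FLO}.

\begin{prop}\label{flo}
There are scalar multiples $\fJ_\eps(\lambda)$ of open periods on $\cC(I_\delta(\lambda))$ with the following properties.
\begin{enumerate}[(a)]
\item $\fJ_\eps(\lambda)(v_{\eps'})=0$ for $\eps'\ne\eps$, and for a constant $c_\eps\neq0$,
$$\fJ_\eps(\lambda)(v_\eps)=c_\eps\prod_{a<b}\gamma(\lambda_a-\lambda_b,\ \delta^{\eps_a}\times(\delta^{\eps_b})^\vee\eta).$$
\item $\fJ_{w\eps}(w\lambda)\circ\mathcal N(w,\lambda)=\fJ_\eps(\lambda)$ for all $w\in S_m$.
\item $\fJ_\eps(\lambda)$ is holomorphic at $\lambda=0$. If $\eps$ has as many plus signs as minus signs, then $\fJ_\eps(0)$ is non-zero and supported on the split forms.
\end{enumerate}
\end{prop}

The gamma factor $\gamma(u,\cdot)$ in (a) has no real zeros or poles when $\eps_a=\eps_b$. When $\eps_a\ne\eps_b$, it has a simple zero at $u=0$. If moreover $\delta$ is cuspidal, it is $u/(u-1)$ times a function without real zeros or poles.

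We may, and do, arrange that
\begin{equation}\label{swap}
\fJ_{-\eps}=\fJ_\eps\circ\omega .
\end{equation}
Indeed, by (a) the two sides differ by a constant, and by (b) this constant depends only on the number $p$ of plus signs. For $p\neq m/2$ we rescale. For $p=m/2$, (b) gives $\fJ_{-\eps}(0)=\fJ_\eps(0)$, so the constant is $1$ by (c).

\section{Periods of standard modules}

\subsection{Notation}
Fix a cuspidal $\rho\cong\rho^\tau$ and a cuspidal support $\sum d_i\,\nu^i\rho$ for $G_n$, and put $N=\sum d_i$. A \textit{word} is a sequence $\bi=(i_1,\dots,i_N)$ in which each $i$ occurs $d_i$ times. We write $I(\bi)=I_\rho(\bi)$.

For a segment $\Delta=[a,b]$, let $\delta_\Delta$ be the irreducible quotient of $\nu^a\rho\times\cdots\times\nu^b\rho$. Its non-zero Jacquet modules are obtained by cutting $\Delta$ into subsegments, listed from the highest to the lowest \cite[9.5]{Zel}. We always write a multisegment as $\m=\Delta_1+\cdots+\Delta_t$, where $\Delta_j=[a_j,b_j]$ and the pairs $(a_j,b_j)$ are lexicographically non-increasing. Then
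$$\Sigma(\m)=\delta_{\Delta_1}\times\cdots\times\delta_{\Delta_t}$$
is a standard module, and $\pi(\m)$ is its unique irreducible quotient.

Let $\bi(\m)$ be the word $(a_1,\dots,b_1,\dots,a_t,\dots,b_t)$. Call a position $k$ \textit{inner} if $k$ and $k+1$ lie in the same segment. For $\bi=\bi(\m)$, the module $\Sigma(\m)$ is the quotient of $I(\bi)$ by the images of the intertwining operators $I(s_k\bi)\to I(\bi)$, with $k$ inner \cite[\S2 and 9.1]{Zel}.

Let $\cO=\C[[z_1,\dots,z_N]]$, with maximal ideal $\cO_+$. Let $\cP_\bi$ be the representation $I_\rho(\bi+z)$ with coefficients in $\cO$, and put $\cP=\bigoplus_\bi\cP_\bi$. The product map gives elements $v_{\bi,\eps}\in\cC(\cP_\bi)$ for $\eps\in\{\pm\}^N$. Let $\cH(\pi)$ be the space of $G_n$-maps $\cP\to\pi$ that vanish on $\cO_+^k\cP$ for some $k$.

\subsection{The ordering argument}
The following is the analogue of \cite[Lemma 3.3]{Gur} for unitary groups.

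\begin{lem}\label{key}
Write $\Sigma(\m)=\sigma_1\times\cdots\times\sigma_s$, where each $\sigma_l$ is the product of all the copies of one segment. Then the product map $\bigotimes_l\cC(\sigma_l)\to\cC(\Sigma(\m))$ is onto.
\end{lem}
\begin{proof}
Apply Lemma \ref{geom} to the $t$ factors $\delta_{\Delta_i}$. A contributing orbit cuts each $\Delta_i$ into consecutive, possibly empty, pieces $\Delta_{i1},\dots,\Delta_{it}$, in increasing order, with $\Delta_{ij}=\Delta_{ji}$.

Suppose that some off-diagonal piece is non-empty. Let $i$ be the first row with such a piece, and let $j$ be maximal with $\Delta_{ij}\neq\emptyset$. Then $j>i$, and $\Delta_{ij}$ is the top piece of $\Delta_i$. By the minimality of $i$, the piece $\Delta_{ji}$ is the bottom piece of $\Delta_j$. Hence $\Delta_{ij}=[a_j,b_i]$, with $a_j\ge a_i$ and $b_j\ge b_i$. Our ordering forces $\Delta_i=\Delta_j=\Delta_{ij}$.

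Now delete the rows and columns $i,j$ and repeat. We find that $n_{ij}=0$ unless $\Delta_i=\Delta_j$. So all contributing orbits lie in $X_Q^\circ$, where $Q$ is the parabolic subgroup for the factors $\sigma_l$.
\end{proof}

\subsection{Repeated segments}
Let $\delta=\delta_\Delta$ and $\cO_m=\C[[z_1,\dots,z_m]]$, and let $\cQ$ be $I_\delta(z)$ with coefficients in $\cO_m$. Put $Z=\cO_m^{S_m}$, with maximal ideal $Z_+$.

\begin{lem}\label{repeated}
The space $\cC(\delta^{\times m})$ has dimension $2^m$. There is an intertwining map $B:\cQ/Z_+\cQ\to\delta^{\times m}$ such that this space is spanned by the elements $B(gv_\eps)$, with $g\in\cO_m$ and $\eps\in\{\pm\}^m$.
\end{lem}
\begin{proof}
The dimension is given by \cite[Theorem 3]{BP}, since base change has degree $2^m$ at $\delta^{\times m}$.

The rule $(w\varphi)(wz)=\mathcal N(w,z)\varphi(z)$ defines a semilinear action of $S_m$ on $\cQ$, with $s_k\equiv1$ modulo $z_k-z_{k+1}$. So the divided differences preserve $\cQ$. Together with $\cO_m$ they generate the matrix algebra $\mathrm{End}_Z(\cO_m)$. Hence $\cQ=\cO_m\otimes_Z\cQ^{S_m}$, and $\cQ^{S_m}/Z_+\cQ^{S_m}=\delta^{\times m}$. Put $D=\prod_{a<b}(z_a-z_b)$. The longest divided difference $\partial\varphi=\sum_ww(D^{-1}\varphi)$ maps $\cQ$ to $\cQ^{S_m}$. Let $B$ be the induced map to $\delta^{\times m}$.

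For $0\le p\le m$, let $\eps(p)$ consist of $p$ plus signs followed by $m-p$ minus signs. Put $W_p=S_p\times S_{m-p}$ and $Z_p=\cO_m^{W_p}$. By Proposition \ref{flo}(b) and (c), $\fJ_{\eps(p)}$ maps $\cC(\cQ^{S_m})$ to $Z_p$. We obtain a map
$$\cC(\delta^{\times m})\to\bigoplus_pZ_p/Z_+Z_p$$
to a space of dimension $\sum_p\binom mp=2^m$.

By (a), $h=\fJ_{\eps(p)}(v_{\eps(p)})$ is a unit times $\prod_{a\le p<b}(z_a-z_b)$, so $D/h\in\cO_m$. For $g\in Z_p$, the element $\partial(gDh^{-1}v_{\eps(p)})$ is sent to $|W_p|\,g$ by $\fJ_{\eps(p)}$, and to $0$ by $\fJ_{\eps(p')}$ for $p'\ne p$. The span of the elements $B(gv_\eps)$ therefore surjects onto a space of dimension $2^m$.
\end{proof}

\begin{prop}\label{span}
If $\m$ has $t$ segments, then $\dim\cC(\Sigma(\m))\le2^t$. For $\pi=\Sigma(\m)$ or $\pi=\pi(\m)$, the space $\cC(\pi)$ is spanned by the elements $\phi(gv_{\bi,\eps})$, with $\phi\in\cH(\pi)$ and $g\in\cO$.
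\end{prop}
\begin{proof}
The bound follows from Lemmas \ref{key} and \ref{repeated}.

The factors of $\nu^a\rho\times\cdots\times\nu^b\rho$ are distinct, so its product map is onto by Lemma \ref{geom}. Hence $\cC(\delta_\Delta)$ is spanned by images of products of the $v^\pm\in\cC(\nu^i\rho)$. This persists after twisting by $\nu^z$ over $\C[[z]]$. Setting the variables within each segment equal gives a map from $\cP_{\bi(\m)}$ to the product of these twists of the $\delta_{\Delta_j}$. Compose it with the product of the maps $B$ to get $\phi\in\cH(\Sigma(\m))$. The two lemmas, with the naturality and associativity of the product map, give the claim for $\Sigma(\m)$. The claim for $\pi(\m)$ follows by right exactness.
\end{proof}

\section{Periods of irreducible representations}

\subsection{The quiver Hecke algebra}
The group $S_N$ acts on $\bigoplus_\bi\C(z)1_\bi$ by permuting variables and letters. In the crossed product, let $R$ be the algebra generated by the $1_\bi$, the $z_a$, and the elements $\psi_k$ given by
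$$\psi_k1_\bi=\begin{cases}(z_k-z_{k+1})^{-1}(s_k-1)1_\bi&\text{if }i_k=i_{k+1},\\ s_k(z_k-z_{k+1})1_\bi&\text{if }i_k=i_{k+1}+1,\\ s_k1_\bi&\text{otherwise.}\end{cases}$$
This is the quiver Hecke algebra of \cite{KL,Rou}. The $\C[z]$-module $1_\bi R$ is free, with a basis $1_\bi\psi_w$ ($w\in S_N$) obtained from a choice of reduced expressions. A hat will denote completion along the central subalgebra $\C[z]^{S_N}$. An $R$-module is \textit{nilpotent} if it is finite-dimensional and the $z_a$ act nilpotently.

The operators $\mathcal N(w,\bi+z)$ make $S_N$ act semilinearly on $\cP\otimes_\cO\mathrm{Frac}(\cO)$. Let $\mathcal I(w)$ be the unnormalized intertwining operators, viewed semilinearly in the same way. For real $u=\lambda_k-\lambda_{k+1}$, the operator $\mathcal I(s_k)$ has only a simple pole at $u=0$, and the normalizing factor is $u/(u-1)$ times a function without real zeros or poles \cite{Sha}. It follows that $\widehat R$ preserves $\cP$. It also follows that on each $\cP_\bi$,
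\begin{equation}\label{tri}
\psi_w=(\text{unit of }\cO)\,\mathcal I(w)+\text{a combination of the }\mathcal I(w'),\ \ell(w')<\ell(w).
\end{equation}
In particular $\cH(\pi)$ is a right $R$-module. The next lemma is a form of known equivalences \cite{Hei,BK,Rou}; the inverse functor is modelled on \cite{KKK}. We prove it because the normalization matters.

\begin{lem}\label{equiv}
The functor $\cH$ is an equivalence from finite length representations with the given cuspidal support to nilpotent right $R$-modules. Its inverse is $H\mapsto H\otimes_{\widehat R}\cP$.
\end{lem}
\begin{proof}
By Bernstein's second adjointness, $\dim\cH(\pi)1_\bi$ is the multiplicity of $\nu^{i_1}\rho\otimes\cdots\otimes\nu^{i_N}\rho$ in the opposite Jacquet module of $\pi$. So $\cH$ is exact, it kills no non-zero object, and $\dim\cH(I(\bi))=N!$. It is enough to show that the unit map $H\to\cH(H\otimes\cP)$ is bijective.

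First let $H=\C\otimes_\cO1_\bi\widehat R$, which has dimension $N!$. Then $H\otimes\cP=I(\bi)$, and we must see that the maps $\cP\to I(\bi)$ induced by the $1_\bi\psi_w$ are linearly independent. Given a relation, choose $w$ of maximal length occurring in it. Take a section $\varphi$ supported in a small neighbourhood of $Pw^{-1}$, where $P$ is the inducing parabolic subgroup. Then $(\mathcal I(w')\varphi)(1)=0$ for $w'\ne w$ with $\ell(w')\le\ell(w)$, since these integrals are taken over cells whose closures miss $Pw^{-1}$. On the other hand, $(\mathcal I(w)\varphi)(1)$ is holomorphic, and can be made non-zero at $z=0$. By \eqref{tri} this contradicts the relation.

By exactness in $H_0$, the unit is bijective for $H_0\otimes_\cO1_\bi\widehat R$ whenever $H_0$ is an $\cO$-module of finite length. Every nilpotent module has a presentation by sums of these, and both functors are right exact.
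\end{proof}

Let $L(\pi)=\cH(\pi)^*$, a left $R$-module. Since $\cC(\pi)=\cH(\pi)\otimes_{\widehat R}\cC(\cP)$, we have
\begin{equation}\label{dual}
\cC(\pi)^*=\Hom_{\widehat R}(\cC(\cP),L(\pi)).
\end{equation}

\subsection{The module of periods}
Let $\mathcal U=\bigoplus_{\bi,\eps}\C(z)[\bi,\eps]$, where $\eps\in\{\pm\}^N$. The group $S_N$ permutes variables, letters and signs, so $\mathcal U$ is an $R$-module. It has the $R$-linear involution $\omega[\bi,\eps]=[\bi,-\eps]$. Put
$$e_{\bi,\eps}=\prod_{\substack{a<b,\ \eps_a\ne\eps_b\\ i_b-i_a\in\{0,1\}}}(z_a-z_b),\qquad e'_{\bi,\eps}=\prod_{\substack{(a,b):\ \eps_a\neq\eps_b\\ i_b=i_a+1}}(z_a-z_b).$$
In the second product there is no condition on the order of $a$ and $b$. Hence the operator $e'$, which multiplies $[\bi,\eps]$ by $e'_{\bi,\eps}$, commutes with $S_N$ and with $\omega$.

Let $\cM\subset\mathcal U$ be the $R$-submodule generated by the elements $e_{\bi,\eps}[\bi,\eps]$. Its elements have polynomial coordinates. Indeed, consider the polynomial tuples $(g_{\bi,\eps})$ such that $g_{\bi,\eps}\equiv g_{\bi,(ab)\eps}$ modulo $z_a-z_b$ whenever $i_a=i_b$. They form an $R$-submodule containing the generators.

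\begin{thm}\label{algebraic}
For irreducible $\pi$ with the given cuspidal support, there is an isomorphism $\cC(\pi)^*\cong\Hom_R(\cM,L(\pi))$ which commutes with $\omega$. Thus $m_x(\pi)$ is the dimension of the $\kappa(x)$-eigenspace of $\omega$ on $\Hom_R(\cM,L(\pi))$.
\end{thm}
\begin{proof}
Apply Proposition \ref{flo} to $\delta=\rho$. Define a map from $\cC(\cP)$ to $\mathcal U\otimes_{\C(z)}\mathrm{Frac}(\cO)$ by
$$\fJ(c)=\sum_\eps e'_{\bi,\eps}\,\fJ_\eps(\bi+z)(c)\,[\bi,\eps],\qquad c\in\cC(\cP_\bi).$$
It is $\widehat R$-linear by (b), and it commutes with $\omega$ by \eqref{swap}. By (a), up to a unit, $\fJ_\eps(\bi+z)(v_{\bi,\eps})$ is the product of the $z_a-z_b$ with $i_a=i_b$, divided by the product of those with $i_a=i_b+1$. Both products are taken over $a<b$ with $\eps_a\ne\eps_b$. Therefore
\begin{equation}\label{gens}
\fJ(v_{\bi,\eps})=(\text{unit of }\cO)\ e_{\bi,\eps}[\bi,\eps].
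\end{equation}

\textit{The image of $\fJ$ is $\widehat\cM$.} It contains $\widehat\cM$ by \eqref{gens}, and it is finitely generated because of the common denominator. If it were larger, its quotient by $\widehat\cM$ would have a simple quotient. This simple module is nilpotent, so it is $L(\pi')$ for an irreducible $\pi'$. By \eqref{dual} we would get a non-zero functional on $\cC(\pi')$ vanishing on all the $\phi(gv_{\bi,\eps})$. This contradicts Proposition \ref{span}.

\textit{Every map $\cC(\cP)\to L(\pi)$ factors through $\fJ$.} Let $\pi=\pi(\m)$, where $\m$ has $t$ segments, and put $\Sigma=\Sigma(\m)$ and $\bi=\bi(\m)$. Since $L(\pi)\subset L(\Sigma)$, it suffices to show that the surjection
$$\cC(\Sigma)\to\cH(\Sigma)\otimes_R\cM$$
is bijective. By Proposition \ref{span}, we need only show that the target has dimension at least $2^t$.

By Lemma \ref{equiv} and the presentation of $\Sigma$ in \S3.1, $\cH(\Sigma)$ is the quotient of $1_\bi R$ by the right ideal generated by all $1_\bi z_a$ and by the $1_\bi\psi_k$ with $k$ inner. Consider
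$$\cM_0=1_\bi\cM\Big/\sum_{k\text{ inner}}\left(1_\bi\psi_k\cM+(z_k-z_{k+1})1_\bi\cM\right).$$
It is a finitely generated module over $\C[u_1,\dots,u_t]$, where $u_j$ is the common image of the variables of the $j$-th segment. Its fibre at $u=0$ is $\cH(\Sigma)\otimes_R\cM$.

There are $2^t$ sequences $\eps$ which are constant on each segment. For each of them, take the $[\bi,\eps]$-coordinate of an element of $1_\bi\cM$ and specialize it to $\C[u]$. For inner $k$, the operator $1_\bi\psi_k$ includes the factor $z_k-z_{k+1}$. So we obtain a map $\cM_0\to\C[u]^{2^t}$. For such $\eps$, every factor of $e_{\bi,\eps}$ involves two different segments, so $e_{\bi,\eps}$ does not specialize to zero. Thus $\cM_0$ has rank at least $2^t$, and its fibre at $0$ has dimension at least $2^t$.

The theorem now follows from \eqref{dual}.
\end{proof}

\section{The base change map}

\subsection{Notation}
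We use $V,\bG,\bE,Y,f$ as in the introduction. A segment $[a,b]$ corresponds to a Jordan string of $y\in\bE$ with one vector in each degree from $b$ down to $a$. Let $\tE_\bi$ be the variety of pairs $(y,U_\bullet)$, where $U_\bullet$ is a complete graded flag with $U_a/U_{a-1}$ of degree $i_a$ and $yU_a\subset U_{a-1}$. Let $p:\tE=\bigsqcup\tE_\bi\to\bE$ be the projection. Write $\cB_y=\bigsqcup\cB_{y,\bi}$ for its fibres, and put $\cL=p_*\C$. We denote Borel--Moore homology by $H_*$, and suppress shifts when they play no role. The following facts are standard.
\begin{enumerate}[(G1)]
\item We have $\Ext^*_\bG(\cL,\cL)=R$, acting on $H^*_\bG(\tE)=\bigoplus\C[z]1_\bi$ by the formulas of \S4.1. The $z_a$ are the Chern classes of the lines $U_a/U_{a-1}$ \cite{VV}.
\item We have $\cL=\bigoplus_\m L_\m\otimes IC_\m$, and the multiplicity spaces $L_\m$ are the distinct simple nilpotent $R$-modules. The graded projective cover of $L_\m$ is $\Ext^*_\bG(IC_\m,\cL)$ (\cite{Lus}, \cite[\S8.6--8.7]{CG}).
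\item The stabilizer of $y\in\OO_\m$ is connected, with reductive part $A=\prod_\Delta GL_{m_\Delta}$, where $m_\Delta$ is the multiplicity of $\Delta$ in $\m$. There is an $A$-stable affine transversal slice $\cS$ at $y$, which a central cocharacter of $A$ contracts to $y$. The fibre $\cB_y$ has no odd cohomology \cite[\S10]{Lus}.
\end{enumerate}

\begin{lem}\label{words}
Let $y\in\OO_\m$ and $\bi=\bi(\m)$. Then $p(\tE_\bi)=\overline\OO_\m$, and $\cB_{y,\bi}$ is the flag variety of $A$. Moreover $L(\pi(\m))\cong L_\m$, and $\bi$ is the lexicographically largest word with $1_\bi L_\m\ne0$.
\end{lem}
\begin{proof}
The flags in $\cB_y$ fixed by a maximal torus of $A$ are the shuffles of the Jordan strings. Hence $\cB_{y,\mathbf j}\ne\emptyset$ exactly when $\mathbf j$ is a shuffle of the increasing words of the segments. The largest such shuffle is $\bi(\m)$, since one must start with the greatest $a_j$ and then follow a longest segment starting there. The word $\bi(\m)$ determines $\m$, as the segments are its maximal increasing runs.

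The set $p(\tE_\bi)$ is an orbit closure $\overline\OO_\n$ containing $\OO_\m$, so $\bi(\m)\le\bi(\n)$. Since $\OO_\m\subset p(\tE_{\bi(\n)})$, the reverse inequality also holds. Thus $\n=\m$.

In a flag of $\cB_{y,\bi}$, the member of dimension $b_1-a_1+1$ is a single string, because $\ker y$ lies in degrees $\le a_1$. The string $[a_1,b_1]$ maps non-trivially to the string $[a,b]$ only if $a\ge a_1$ and $b\ge b_1$. So this member is given by a line in the multiplicity space of $\Delta_1$. Induction identifies $\cB_{y,\bi}$ with the flag variety of $A$.

By Lemma \ref{equiv} and (G2), $L(\pi(\m))=L_{\m'}$ for a permutation $\m\mapsto\m'$ of the finite set of multisegments. Since $\pi(\m)$ is a quotient of $I(\bi)$, we have $1_\bi L_{\m'}\ne0$. So $\cB_{y',\bi}\ne\emptyset$ for $y'\in\OO_{\m'}$, and $\bi(\m)\le\bi(\m')$. As this holds for every $\m$, the permutation is the identity. The last assertion follows as well.
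\end{proof}

\subsection{A geometric model of the module of periods}
Put $\cF=f_!\C_Y$, and consider the $R$-module
$$\cM'=\Ext^*_\bG(\cF,\cL)=H^\bG_*(Y\times_\bE\tE)=\bigoplus_\theta H^{K}_*(p^{-1}(\bE^\theta)).$$
Here $\theta$ runs over the conjugacy classes of elements of $\bG$ with $\theta^2=1$, and $K$ is the centralizer of $\theta$. The components of the fixed loci $\tE^\theta$ are the varieties $\tE_{\bi,\eps}$ on which $\theta$ acts on $U_a/U_{a-1}$ by $\eps_a$. Each pair $(\bi,\eps)$ occurs for one class $\theta$. Let $c_{\bi,\eps}\in\cM'$ be the fundamental class of $\tE_{\bi,\eps}$.

\begin{prop}\label{model}
The classes $c_{\bi,\eps}$ generate $\cM'$. There is an isomorphism of $R$-modules $\cM'\cong\cM$, under which $\theta\mapsto-\theta$ corresponds to $\omega$.
\end{prop}
\begin{proof}
Each $\tE_{\bi,\eps}$ is a vector bundle over the flag variety of $K$, so its equivariant cohomology is $\C[z]$. Consider the maps
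$$\cM'\longrightarrow\bigoplus_\theta H^*_K(\tE)\longrightarrow\bigoplus_{\bi,\eps}\C[z][\bi,\eps],$$
given by push-forward and by restriction to $\tE^\theta$. The second is injective by the localization theorem. It is $R$-linear, because $H^*_K(\tE)=H^*_K\otimes_{H^*_\bG}H^*_\bG(\tE)$ and $H^*_K$ restricts to $S_N$-invariant tuples. The composite carries $\theta\mapsto-\theta$ to $\omega$.

The normal weights of $\tE_{\bi,\eps}$ are $\pm(z_a-z_b)$, for $a<b$ with $\eps_a\neq\eps_b$. Here either $i_b=i_a$, along the flag variety, or $i_b=i_a+1$, along the fibre. So $c_{\bi,\eps}$ is sent to $\pm e_{\bi,\eps}[\bi,\eps]$. It remains to prove that the first map is injective and that the $c_{\bi,\eps}$ generate.

We argue by stratification, as in \cite{Kato}. The $\bG$-orbits in $f^{-1}(\OO_\m)$ correspond to the conjugacy classes of $\theta\in A$ with $\theta^2=1$. The homology over such an orbit is
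$$\Gamma_{\m,\theta}=H^{A^\theta}_*(\cB_y)=H^*_{A^\theta}\otimes_{H^*_A}H_*^A(\cB_y).$$
By (G3) it is even, and free over $H^*_{A^\theta}$. So the long exact sequences of the stratification break up, and $\cM'$ has a filtration by support with subquotients $\Gamma_{\m,\theta}$.

\textit{Injectivity.} Take a non-zero element of $\cM'$, with non-zero leading term in $\Gamma_{\m,\theta}$. Restrict its image in $H_K^*(\tE)$ to $\cB_y$. The result is the image of the leading term under the map from the costalk to the stalk of $\cL$ at $y$, taken on a slice to $Ky$ in $\bE$. The tangent space to this slice is the sum of $T_y\cS^\theta$ and the $(-1)$-eigenspace of $\theta$ in $\bE$. A maximal torus of $A^\theta$ has no zero weights on it, since it contains both $\theta$ and the contracting cocharacter. So the map from costalk to stalk is bijective after localization, and injective by freeness.

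\textit{Generation.} Fix $(y,\theta)$ and let $\bi=\bi(\m)$. By Lemma \ref{words}, $\cB_{y,\bi}$ is the flag variety of $A$. A component $C$ of $\cB_{y,\bi}^\theta$ is a flag variety of $A^\theta$. Let $\eps$ be its sequence of signs. The irreducible variety $\tE_{\bi,\eps}$ lies over $\overline\OO_\m$, so the leading term of $c_{\bi,\eps}$ is $[C]\in\Gamma_{\m,\theta}$.

The variety $\tE\times_\bE\tE_\bi$ also lies over $\overline\OO_\m$, and its strata have even homology. Hence restriction to $\OO_\m$ is a surjection
$$R1_\bi=H_*^\bG(\tE\times_\bE\tE_\bi)\longrightarrow\Hom_{H_A^*}\left(H_*^A(\cB_{y,\bi}),H^A_*(\cB_y)\right).$$
Consider the homomorphisms that factor through integration over $\cB_{y,\bi}$. They show that the submodule generated by $[C]$ contains $\left(\int_Cg\right)\otimes H_*^A(\cB_y)$ for every $g\in\C[z]$. The $z_a$ generate $H^*_{A^\theta}(C)$, so these integrals exhaust $H^*_{A^\theta}$. Thus $[C]$ generates $\Gamma_{\m,\theta}$. Induction along the filtration finishes the proof.
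\end{proof}

\begin{thm}\label{main}
There is an isomorphism $\cC(\pi(\m))^*\cong\Omega(\m)$, under which $\omega$ corresponds to $\theta\mapsto-\theta$. In particular, $m_x(\pi(\m))=\dim\Omega(\m)^{\kappa(x)}$.
\end{thm}
\begin{proof}
By Theorem \ref{algebraic}, Lemma \ref{words} and Proposition \ref{model}, we have to identify $\Hom_R(\cM',L_\m)$ with $\Omega(\m)$.

Embed $Y$ as an open subset of a smooth variety $Y_0$ which is projective over $\bE$. Let $Y_1\to\partial=Y_0\setminus Y$ be a projective resolution of singularities. We make both choices equivariantly for $\bG$ and for $\theta\mapsto-\theta$. Let $\cF_0,\cF_1,\cF_\partial$ be the direct images on $\bE$ of the constant sheaves on $Y_0,Y_1,\partial$.

The complexes $\cF_0$ and $\cF_1$ are pure of weight $0$ \cite{Sai}. The complex $\cF_\partial$ has weights $\le0$. So does the cone of $\cF_\partial\to\cF_1$, since the fibres of $Y_1\to\partial$ are projective and non-empty. The long exact sequences of perverse cohomology therefore give an exact sequence
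\begin{equation}\label{seq1}
0\to\Gr^W_k\,\pH^k\cF\to\pH^k\cF_0\to\pH^k\cF_1 .
\end{equation}

We claim that the sequence
\begin{equation}\label{seq2}
\Ext^*_\bG(\cF_1,\cL)\to\Ext^*_\bG(\cF_0,\cL)\to\cM'\to0
\end{equation}
is exact. Its first two terms are $H_*^\bG(Y_j\times_\bE\tE)$ for $j=1,0$. It is exact at $\cM'$, because $\cM'$ is generated by classes of invariant cycles, whose closures we can take.

For exactness in the middle, note that the fibres of $Y_0$ and $\tE$ over $y$ have pure cohomology. Indeed, they are projective, and by the contraction in (G3) they have the same cohomology as the smooth preimages of $\cS$. Stratifying by orbits, we see that the middle term is pure, that is, equal to its lowest weight part. The kernel of the map to $\cM'$ is the image of $H_*^\bG(\partial\times_\bE\tE)$, hence of the lowest weight part of this group. A proper surjection is onto on lowest weight parts of Borel--Moore homology \cite[\S8.2]{Del}. This proves the claim.

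By the decomposition theorem, each $\cF_j$ is a sum of shifts of complexes $IC_\n$. Hence (G2) gives
$$\Hom_R\left(\Ext^*_\bG(\cF_j,\cL),L_\m\right)=\bigoplus_k\Hom(IC_\m,\pH^k\cF_j).$$
This is compatible with $\cF_0\to\cF_1$, since extensions of positive degree between simple perverse sheaves act by zero on $L_\m$. Now apply $\Hom_R(-,L_\m)$ to \eqref{seq2}, apply $\Hom(IC_\m,-)$ to \eqref{seq1}, and compare.
\end{proof}

\section{Applications}

\subsection{The Zelevinsky involution}
\begin{thm}\label{zel}
For every irreducible $\pi$ and every $x$, we have $m_x(\pi^t)=m_x(\pi)$.\end{thm}
\begin{proof}
The involution commutes with $\tau$ and with the decomposition into cuspidal lines. By Proposition \ref{reduction}, we may therefore place ourselves in the setting of Theorem \ref{algebraic}. Let $w_0$ be the longest element of $S_N$, and put
$$D=\sum_\bi\Big(\prod_{a<b,\ i_a=i_b+1}(z_a-z_b)\Big)1_\bi,\qquad g=w_0D .$$
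Up to signs, conjugation by $D$ moves the linear factor in the definition of $\psi_k$ from the case $i_k=i_{k+1}+1$ to the case $i_k=i_{k+1}-1$. Conjugation by $w_0$ moves it back. So $g$ normalizes $R$, and twisting a module by $g$ reverses the words that occur in it. The Zelevinsky involution has the same effect on cuspidal Jacquet modules \cite[Th\'eor\`eme 1.7]{Aub}. By Lemma \ref{words}, a simple module is determined by its largest word. Hence the twist of $L(\pi)$ is $L(\pi^t)$.

Let $T$ be the operator on $\mathcal U$ which replaces each $\eps_a$ by $(-1)^{i_a}\eps_a$. It commutes with $R$ and with $\omega$. The operator $D\,e'^{-1}$ sends the generator $e_{\bi,\eps}[\bi,\eps]$ to
$$\pm\prod_{\substack{a<b,\ \eps_a\ne\eps_b\\ i_a=i_b}}(z_a-z_b)\prod_{\substack{a<b,\ \eps_a=\eps_b\\ i_a=i_b+1}}(z_a-z_b)\ [\bi,\eps].$$
Applying $w_0$ and then $T$, we get a generator again, up to sign. Thus $Tg\,e'^{-1}$ is a bijection of $\cM$. It is semilinear for conjugation by $g$, and it commutes with $\omega$. The result follows from Theorem \ref{algebraic}.
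\end{proof}

\subsection{Jacquet's conjecture}
The trace identifies $\bE^*$ with the endomorphisms of $V$ of degree $1$. The union of the conormal bundles of the orbits is then
$$\Lambda=\{(y,\xi)\in\bE\times\bE^*\::\:y\xi=\xi y\}.$$
Its points are modules over a preprojective algebra of type $A$. Its irreducible components are the closures of the conormal bundles. Call a point \textit{regular} if it lies on only one component, and \textit{odd} if $(y,\xi)$ is $\bG$-conjugate to $(y,-\xi)$.

For an odd point, the conjugating element $g$ can be taken to satisfy $g^2=1$. Indeed, $g^2$ commutes with $y$ and $\xi$. It has a square root $h$ which is a polynomial in $g^2$, and we can replace $g$ by $gh^{-1}$.

\begin{prop}\label{micro}
Let $(y,\xi)$ be a regular point with $y\in\OO_\m$. Suppose that $(y,\theta)\in Y$ and $\theta\xi=-\xi\theta$. Then $m_x(\pi(\m))\ne0$ when $\kappa(x)=1$. If $\theta$ and $-\theta$ are not conjugate in the stabilizer of $y$, then $m_x(\pi(\m))\neq0$ for all $x$.
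\end{prop}
\begin{proof}
We may assume that $\theta\in A$. The fibre $f^{-1}(y)$ is smooth, and its components are conjugacy classes in the stabilizer of $y$. Let $[\theta]\in H_c^*(f^{-1}(y))=H^*(\cF_y)$ be the class of the point $\theta$. An element of $\cM'$ induces a map of stalks $\cF_y\to\cL_y$. Evaluation at $[\theta]$ gives an $R$-linear map
$$\Phi_\theta:\cM'\to H^*(\cL_y)=\bigoplus_\n L_\n\otimes H^*((IC_\n)_y).$$
Take $c_{\bi,\eps}$ and $C$ as in the generation step of Proposition \ref{model}. Then $\Phi_\theta(c_{\bi,\eps})$ is the class of $C$ in the flag variety $\cB_{y,\bi}$, which is non-zero. On the other hand, $\Phi_{\theta'}(c_{\bi,\eps})=0$ for $\theta'$ in a different conjugacy class. So the $\Phi_\theta$ for distinct classes are linearly independent. Also, $\Phi_\theta\circ\omega=\Phi_{-\theta}$.

Put $o=\dim\OO_\m$. The stalk $(IC_\m)_y$ is a line in degree $-o$, and for $\n\ne\m$ the stalk $(IC_\n)_y$ lies in degrees $<-o$. Hence the summand $\n=\m$ above is a submodule isomorphic to $L_\m$. We claim that $\Phi_\theta$ takes values in it.

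The closed subvariety $\cS^\theta\times\{\theta\}$ of the smooth variety $f^{-1}(\cS)$ meets $f^{-1}(y)$ only at $(y,\theta)$. There the two have complementary tangent spaces. So the Gysin morphism from $\C_{\cS^\theta}$ to a shift of $\cF|_\cS$ sends $1$ to $[\theta]$ on the stalk at $y$. Consequently, every value of $\Phi_\theta$ comes from a class of $\cL|_\cS$ with support in $\cS^\theta$.

The function $h(y')=\mathrm{tr}(\xi y')$ vanishes on $\cS^\theta$, because $\theta$ negates $\xi$. So the values of $\Phi_\theta$ lie in the image of
$$H^*\left(R\Gamma_{\{\mathrm{Re}\,h\ge0\}}(\cL|_\cS)\right)_y\longrightarrow H^*(\cL_y).$$
Regularity means that $\xi$ is a non-degenerate conormal vector, so the source is the normal Morse group of $\cL$. For each perverse sheaf $IC_\n$, this group is concentrated in degree $-o$ \cite[\S10.3]{KS}. Its map to $H^*((IC_\n)_y)$ is therefore zero for $\n\ne\m$. This proves the claim.

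The same applies to $-\theta$. Thus $\Phi_\theta+\Phi_{-\theta}$ is a non-zero $\omega$-invariant element of $\Hom_R(\cM,L_\m)$. Under the second hypothesis, $\Phi_\theta-\Phi_{-\theta}$ is a non-zero anti-invariant element. We conclude by Theorem \ref{algebraic}.
\end{proof}

Call $d$ \textit{thin} if there is no $i$ for which $(d_i,\dots,d_{i+5})\ge(1,2,2,2,2,1)$ in every coordinate. This holds if $d$ is supported on five consecutive integers, and also if $\sum d_i\le9$.

\begin{lem}\label{thin}
If $d$ is thin, every point of $\Lambda$ is odd.
\end{lem}
\begin{proof}
Suppose first that $d$ is supported on five consecutive integers. In type $A_5$, every module over the preprojective algebra comes from its Galois covering \cite[\S9]{GLS}. That is, $V$ has a second grading which $y$ preserves and $\xi$ shifts by one. The parity of this grading gives $\theta$.

Otherwise there is an integer $c$, strictly between the two ends of the support, with $d_c\le1$. The endomorphism $y\xi=\xi y$ is nilpotent, so it vanishes on $V_c$. Hence the truncations of $(y,\xi)$ to $\bigoplus_{i\le c}V_i$ and to $\bigoplus_{i\ge c}V_i$ are commuting pairs. Both are odd, by induction on the width of the support. Rescale the two conjugating elements so that they agree on $V_c$, and glue them.
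\end{proof}

\begin{thm}\label{jacquet}
Let $\pi\cong\pi^\tau$ be an irreducible representation of $G_n$.
\begin{enumerate}
\item Suppose that on each $\tau$-stable cuspidal line, the multisegment of $\pi$ is rigid or its support is thin. Then $\pi$ is distinguished by the quasi-split unitary group.
\item Suppose that $n\le9$. Then $\pi$ is distinguished by the quasi-split unitary group. It is distinguished by every unitary group if and only if its cuspidal support contains a $\tau$-invariant representation.
\end{enumerate}
\end{thm}
\begin{proof}
(1) If $\m$ is rigid, the open orbit in its conormal bundle consists of regular points and is stable under $\xi\mapsto-\xi$. If the support is thin, every regular point is odd by Lemma \ref{thin}. In both cases Proposition \ref{micro} applies. So each factor $\pi_j$ in Proposition \ref{reduction} is distinguished for the forms with $\kappa=1$. A factor of odd degree is then distinguished for both classes of forms, as they are proportional. In that case $\pi$ is distinguished for all $x$. If all the degrees are even, we use that a sum of split forms is split.

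(2) All the supports are thin, so (1) applies. By Proposition \ref{reduction}, it remains to show that $m_x(\pi(\m))\ne0$ for all $x$ when $0<\sum d_i\le9$.

The conjugacy classes in $f^{-1}(y)$ correspond to the decompositions $\m=\m_++\m_-$ given by the eigenspaces of $\theta$. We need a regular odd point for which $\m_+\ne\m_-$. This is automatic if some segment of $\m$ has odd multiplicity.

Otherwise write $\m=2^k\n$, where $k\ge1$ and $\n$ has a segment of odd multiplicity. The total length of $\n$ is at most $4$. Preprojective algebras of type $A_l$ with $l\le4$ have finite representation type \cite[\S3]{GLS}, so $\n$ is rigid. A module $P$ has an open orbit in $\Lambda$ exactly when $\Ext^1(P,P)=0$; this follows from the dimension formula of \cite[Lemma 1]{CB}. Let $P$ be the module with open orbit for $\n$, and let $\theta$ be an involution exhibiting it as odd. Then $P^{\oplus2^k}$ has an open orbit, so it is a regular point over $\OO_\m$. The involution $\theta^{\oplus 2^k}$ has $\m_\pm=2^k\n_\pm$, and these two multisegments are different.
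\end{proof}

\end{document}
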